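\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eg}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cq}{\hfill$\square$\medskip}
\newcommand{\proof}{\noindent{\bf Proof:}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{\bf CONDITIONED TREES IN CONES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a centered random walk in $\R^d$ indexed by a critical Galton-Watson tree with $n$ vertices. For a large class of cones, including all Lipschitz cones, we show that the probability that the tree stays in the cone is asymptotic to a constant times $n^{-p/4}$. The exponent $p$ comes from an eigenvalue problem whose potential is the maximal solution of $\Delta u=u^2$ in the cone. Under this conditioning, the rescaled tree converges to a universal limit, the Brownian snake started from the apex and conditioned to stay in the cone. In the plane, $p$ is determined by a Lam\'e equation. Applications are given to the enumeration of trees in the quarter plane and to the Pareto front of a branching random walk.
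\end{abstract}

\section{Introduction}

The purpose of this work is to find the probability that a large random tree embedded in $\R^d$ remains in a cone, and the scaling limit of the tree under this constraint.

Take a critical Galton-Watson tree with $n$ vertices, and give positions to its vertices by summing independent centered increments along the edges. Janson and Marckert \cite{JM} showed that, with positions divided by $n^{1/4}$, this spatial tree converges to the Brownian snake driven by a normalized excursion. In dimension one and for symmetric increments, Le Gall \cite{LG} proved that all positions are positive with probability of order $1/n$, and that the conditioned tree converges to the conditioned snake of Le Gall and Weill \cite{LGW}. This gives access to distances in random quadrangulations \cite{CS}. The key to \cite{LG} is that a tree on the line can be re-rooted at its minimum.

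For ordinary random walks, the passage from the half-line to general cones is due to Denisov and Wachtel \cite{DW,DW2}, with invariance principles by Duraj and Wachtel \cite{DuW}. We carry out the same passage for trees. Re-rooting is then of no help, since a tree in $\R^d$ usually has no minimal vertex for the order defined by a cone. Moreover, the coordinates share the same genealogy, so that even the quarter plane does not reduce to the half-line.

Our main result, Theorem \ref{main}, may be described as follows. Let $u$ be the maximal solution of $\Delta u=u^2$ in the cone $K$. The linearized equation $\Delta H=2uH$ has a positive solution which vanishes on $\partial K$ and is homogeneous of some degree $p>0$. If the root is at $x$, the tree stays in $K$ with probability asymptotic to a constant times $h(x)n^{-p/4}$, where $h$ is a discrete version of $H$. The conditioned tree has a scaling limit which depends only on $K$. The increments need not be symmetric, and they need only have a moment of order larger than $\max(4,p)$, a threshold which cannot be lowered. For lattice walks in dimensions two and three, the complement of $K$ may be as thin as a half-line or a point.

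In a planar wedge, $u$ is a Weierstrass function of the angle and $p$ is given by a Lam\'e operator. We find $p=4$ for the half-plane, $p=3$ for the slit plane, and $p=7.015\ldots$ for the quarter plane. The last value also shows that, in the model of \cite{LG}, the probability of being positive given the tree is far from concentrated around its mean.

Let us discuss earlier work. Abraham and Werner \cite{AW} found the exponents $4$, $2\sqrt2$ and $(\sqrt{17}-1)/2$ for a Brownian snake avoiding a point in dimensions $1$, $2$ and $3$. The corresponding discrete problem is studied in a recent preprint of Le Gall \cite{LG26}, and we claim no priority for the rate of decay in this special case. Trees in a half-space are treated in the physics literature in \cite{TNE}, and the Weierstrass function appears in \cite{BDG} for trees in an interval. Two of our tools are known. The description of a spine as a path killed by its side branches is used in \cite{AW,LGW,Zhu}, and the construction of $h$ by correcting $H$ with a Green potential follows \cite{DW}. A similar singular operator on the sphere occurs in \cite{HJS}. To our knowledge, neither the exponent nor the scaling limit was known for general cones, or even for the quarter plane.

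The paper is organized as follows. Section 2 states the results. Section 3 estimates the probability that an unconditioned tree leaves $K$. This probability is the killing rate of the spine, which is studied in Section 4. Section 5 handles the conditioning on the size by a telescoping identity along the spine, and gives an upper bound of the right order. Section 6 shows that the part of the tree near the apex can be removed. Section 7 proves the main result, and Section 8 is devoted to planar cones.

\section{Assumptions and statement of the main result}

Let $d\geq2$, and let $K\neq\R^d$ be a nonempty connected open set invariant under positive dilations. We set
$$\Sigma=K\cap S^{d-1},\quad \delta(x)={\rm dist}(x,K^c),\quad \br x=1+|x|,\quad \varrho(x)=(1+\delta(x))^{-2}.$$
Note that $\delta(x)\leq|x|$. We write $B(x,r)$ for open balls and $B_r=B(0,r)$.

The offspring distribution $\mu$ is critical and aperiodic, with variance $\sigma^2>0$ and a finite exponential moment. We set $\kappa=(\sigma/2)^{1/2}$. The displacement law $\gamma$ is centered with identity covariance matrix. Other nondegenerate covariances are covered by a linear change of coordinates. We assume that one of the following conditions holds; it also specifies the state space $\X$.
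\begin{description}
\item{(A)} There is $a_0>0$ such that $B(z,t)\setminus K$ contains a ball of radius $a_0t$, for all $z\in K^c$ and $t>0$. In this case $\X=\R^d$.
\item{(B)} We have $d\leq3$, the group $\X$ generated by the support of $\gamma$ is a lattice, and $K^c$ lies within bounded distance of $\X\setminus K$.
\end{description}
Every Lipschitz cone, and in particular every convex cone, satisfies (A).

We refer to \cite{Zu} for the Brownian snake. Let $\N_x$ be its excursion measure from $x$ and let ${\cal R}$ be its range. By \cite[Chapter VI]{Zu}, the function
$$u(x)=4\,\N_x({\cal R}\cap K^c\neq\varnothing),\qquad x\in K,$$
is the maximal nonnegative solution of $\Delta u=u^2$ in $K$. By scaling, $u(x)=|x|^{-2}\omega(x/|x|)$ for some function $\omega$ on $\Sigma$. Furthermore,
\begin{equation}\label{ubound}
c\,\delta^{-2}\leq u\leq C\delta^{-2},\qquad |\nabla^ku|\leq C_k\,\delta^{-2-k}.
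\end{equation}
The upper bound follows by comparison with $B(x,\delta(x))$. The lower bound follows by comparison with a ball of $K^c$ under (A), and with a point under (B), since $\N_x(y\in{\cal R})=(2-d/2)|x-y|^{-2}$ for $d\leq3$. The derivative bounds are interior elliptic estimates. Here and below, $c$ and $C$ denote positive constants depending only on $K,\mu,\gamma$, unless an index indicates otherwise.

Let ${\cal L}$ be the Friedrichs extension of $-\Delta_{S^{d-1}}+2\omega$ from $C_c^\infty(\Sigma)$. Its form domain lies in $H^1_0(\Sigma)$, so that ${\cal L}$ has compact resolvent. Let $(\varphi_j)$ be an orthonormal basis of eigenfunctions, with eigenvalues $0<\lambda_1<\lambda_2\leq\cdots$ and $\varphi_1>0$. Define $p_j>0$ and $H_j$ by
$$p_j(p_j+d-2)=\lambda_j,\qquad H_j(x)=|x|^{p_j}\varphi_j(x/|x|)\,\one_K(x).$$
Then $\Delta H_j=2uH_j$ in $K$. We write $p,\varphi,H$ for $p_1,\varphi_1,H_1$. Our last assumption is
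\begin{equation}\label{mom}
\int|y|^s\,\gamma(dy)<\infty\quad\hbox{for some }s>\max(4,p).
\end{equation}

Under $\P_x$, $\T$ is a Galton-Watson plane tree with offspring distribution $\mu$ and root $\varnothing$, and $(U_v)_{v\in\T}$ is the random walk indexed by $\T$ with step law $\gamma$ and $U_\varnothing=x$. If $|\T|$ is the number of vertices, it is classical that
$$\pi_n:=\P_x(|\T|=n)\sim(\sigma\sqrt{2\pi})^{-1}n^{-3/2}.$$
For large $n$ we set $\P^n_x=\P_x(\cdot\mid|\T|=n)$. The event of interest is
$$\A=\{U_v\in K\hbox{ for every }v\in\T\setminus\{\varnothing\}\}.$$
For a spatial tree with $n$ vertices, let $C(k)$ and $V(k)$ be the generation and the position of the vertex visited at time $k\in\{0,\ldots,2n-2\}$ by the contour exploration. We interpolate linearly and set
$$\Theta=\Big(\frac{\sigma}{2}n^{-1/2}C((2n-2)t),\ \kappa n^{-1/4}V((2n-2)t)\Big)_{0\leq t\leq1}.$$
This is an element of ${\cal C}=C([0,1],\R\times\R^d)$.

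Let $\eg$ be a normalized Brownian excursion. Given $\eg$, let $Z^z$ be the continuous Gaussian process with mean $z\in\R^d$ whose coordinates are independent, with covariance $\min_{[t,t']}\eg$ at times $t\leq t'$. Its range is denoted by ${\cal R}^z$. We use the following two known results.

\begin{theorem}[\cite{JM}]\label{JM}
If $\kappa n^{-1/4}x_n\to z$, the law of $\Theta$ under $\P^n_{x_n}$ converges to that of $(\eg,Z^z)$.
\end{theorem}

This is stated for $d=1$ in \cite[Theorem 2]{JM}. In higher dimensions, tightness holds coordinatewise, and the finite-dimensional marginals converge by the central limit theorem given the tree.

\begin{theorem}[\cite{LGL}]\label{LGL}
Assume {\rm (B)}.

{\rm (i)} For $x,o\in\X$, the $\P_x$-probability that the tree visits $o$ is at least $c\br{x-o}^{-2}$.

{\rm (ii)} Let $x_n,o^n_1,\ldots,o^n_k\in\X$, with $\kappa n^{-1/4}x_n\to z$ and $\kappa n^{-1/4}o^n_i\to y_i\neq z$. Then
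$$\liminf_{n\to\infty}\P^n_{x_n}(\hbox{the tree visits some }o^n_i)\geq P({\cal R}^z\hbox{ contains some }y_i).$$
\end{theorem}

Part (i) follows from \cite[Theorem 7]{LGL} and irreducibility. Part (ii) follows from the joint convergence of local times, and the fact that the limiting local time at $y_i$ is a.s.\ positive when $y_i\in{\cal R}^z$ \cite[Theorem 4 and Proposition 2]{LGL}.

We can now state our results.

\begin{theorem}\label{main}
There are a constant $c_K\in(0,\infty)$ and a probability measure ${\bf Q}_K$ on ${\cal C}$, both depending only on $K$, and a function $h:\X\to[0,\infty)$ with $h(x)=H(x)+O(\br x^{p-b})$ for some $b>0$, such that the following holds. Let $x_n\in\X$ with $|x_n|=o(n^{1/4})$. Then
$$\P^n_{x_n}(\A)=c_K\,\kappa^p\,n^{-p/4}\big(h(x_n)+o(\br{x_n}^p)\big).$$
If $\liminf h(x_n)\br{x_n}^{-p}>0$, the law of $\Theta$ under $\P^n_{x_n}(\cdot\mid\A)$ converges weakly to ${\bf Q}_K$. In particular, this holds when $x_n=x$ is fixed and $h(x)>0$.
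\end{theorem}

\begin{theorem}\label{cont}
As $z\to0$, we have $P({\cal R}^z\subset K)=c_KH(z)+o(|z|^p)$. If $z\to0$ with $\delta(z)/|z|$ bounded away from $0$, the law of $(\eg,Z^z)$ given $\{{\cal R}^z\subset K\}$ converges weakly to ${\bf Q}_K$.
\end{theorem}

\noindent{\bf Remarks.} (a) We will see that $h(x)>0$ under the following condition: for some $\eta>0$ and every $R$, the random walk started from $x$ can reach $\{y:|y|\geq R,\ \delta(y)\geq\eta|y|\}$ without leaving $K$ after time $0$.

(b) The threshold in (\ref{mom}) cannot be lowered. Theorem \ref{JM} itself fails for tails heavier than $t^{-4}$ \cite{JM}. Suppose next that $\gamma(\{|y|>t,\ \delta(y)>\eta|y|\})\geq ct^{-s'}$ for large $t$, with $4<s'<p$. A single jump of size $n^{1/4}$ from the root then gives $\P^n_0(\A)\geq cn^{-s'/4}$.

(c) The half-line is obtained from the half-plane by adding an independent coordinate. We do not cover the borderline tail condition $o(t^{-4})$ of \cite{LG}.

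\section{Estimates for the probability of leaving the cone}

For $x\in\X$, set
$$w(x)=\P_x(U_v\notin K\hbox{ for some }v\in\T).$$
Let $\Gamma f(x)=\int f(x+y)\gamma(dy)$, let $g$ be the generating function of $\mu$, and put $\psi(t)=1-g(1-t)$. Then $w=1$ outside $K$ and $w=\psi(\Gamma w)$ in $K$. The function $\psi$ is increasing and concave on $[0,1]$, and
\begin{equation}\label{psi}
\begin{aligned}
\psi(t)&=t-\tfrac{\sigma^2}{2}t^2+O(t^3),&\qquad \psi(t)&\leq t-ct^2,\\
\psi'(t)&=1-\sigma^2t+O(t^2),&\psi'(t)&\leq1-ct.
\end{aligned}
\end{equation}
We will often use Taylor's formula in the following form. If $\delta=\delta(x)\geq1$ and $|\nabla^kf|\leq m\delta^{-k}$ on $B(x,\delta/2)$ for $0\leq k\leq3$, then
\begin{equation}\label{taylor}
\int_{|y|<\delta/2}f(x+y)\,\gamma(dy)=f(x)+\tfrac12\Delta f(x)+O(m\delta^{-3}).
\end{equation}

\begin{lemma}\label{comp}
Let $f_1,f_2:\X\to[0,1]$ be measurable. Suppose that at every point, either $f_1\leq f_2$, or both $f_1\leq\psi(\Gamma f_1)$ and $f_2\geq\psi(\Gamma f_2)$. Then $f_1\leq f_2$ everywhere.
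\end{lemma}

\proof Let $t=\sup(f_1-f_2)^+$. Monotonicity and concavity of $\psi$ give $t\leq\psi(t)$. Hence $t=0$ by (\ref{psi}). \cq

\begin{proposition}\label{wprop}
We have $c\varrho\leq w\leq C\varrho$ on $\X$. Moreover, there is $\beta\in(0,1]$ such that $|w-\sigma^{-2}u|\leq C\delta^{-2-\beta}$ on $\X\cap\{\delta\geq1\}$.
\end{proposition}

\proof Put $w_0=\sigma^{-2}u$, so that $\Delta w_0=\sigma^2w_0^2$.

{\it First step.} For $B\geq1$, let $f=\min(1,Bw_0)$ in $K$ and $f=1$ elsewhere. Where $f<1$ we have $\delta\geq c\sqrt B$, and for large $B$ formula (\ref{taylor}) gives
$$\Gamma f\leq f+CB\delta^{-4}\leq f+Cf^2/B.$$
By (\ref{psi}), $\psi(\Gamma f)\leq f+Cf^2/B-cf^2\leq f$ at these points if $B$ is large. Lemma \ref{comp} yields $w\leq f\leq C\varrho$.

{\it Second step.} Under (B), the bound $w\geq c\varrho$ follows from Theorem \ref{LGL}(i). Under (A), let $t=t_0+\delta(x)$ with $t_0$ a large constant. The set $K^c$ contains a ball of radius $a_0t$ within distance $2t$ of $x$. Since $Z^0(1/2)$ has a positive density, Theorem \ref{JM} shows that this ball is visited with $\P^n_x$-probability at least $c$ whenever $t^4\leq n\leq2t^4$. Summing against $\pi_n$ gives $w(x)\geq ct^{-2}$.

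{\it Third step.} Choose $c_0\in(0,1)$ and $C_0$ such that $w\leq C_0w_0$ in $K$ and $w\geq c_0w_0$ on $\{\delta\geq1\}$. Let $\beta_0=\min(1,s-4)$, $0<\eta\leq\beta_0/2$ and $\lambda\in\R$. Set
$$\xi=\lambda w_0^\eta,\qquad f=(1+\xi)w_0.$$
Since $|\nabla w_0|^2\leq Cw_0^3$, a direct calculation gives
\begin{equation}\label{barrier}
\tfrac12\Delta f-\tfrac{\sigma^2}{2}f^2=-\tfrac{\sigma^2}{2}\,w_0^2\,\xi\,(1+\xi+O(\eta)).
\end{equation}
Fix $\eta$ so that the term $O(\eta)$ is at most $c_0/2$ in absolute value. Let $\bar f=(f\vee0)\wedge1$ in $K$. Outside $K$, let $\bar f=1$ if $\lambda>0$ and $\bar f=0$ if $\lambda<0$.

Take $|\lambda|$ large, and consider $x\in K$ with $c_0-1\leq\xi(x)\leq C_0$. Then $\delta=\delta(x)$ is large, $\bar f(x)=f(x)$, and $|f|\leq1$ on $B(x,\delta/2)$. Let $I$ be the left side of (\ref{taylor}). We have $\Gamma\bar f(x)\leq I+C\delta^{-s}$ if $\lambda>0$, and $\Gamma\bar f(x)\geq I$ if $\lambda<0$. By (\ref{psi}) and (\ref{taylor}),
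$$\psi(I+O(\delta^{-s}))=f(x)+\tfrac12\Delta f(x)-\tfrac{\sigma^2}{2}f(x)^2+O(\delta^{-4-\beta_0}),$$
with constants independent of $\lambda$. The quantity (\ref{barrier}) has the sign of $-\lambda$ and absolute value at least $c|\lambda|\delta^{-4-2\eta}$, so it dominates the error. At such a point, we thus have $\psi(\Gamma\bar f)\leq\bar f$ if $\lambda>0$ and $\psi(\Gamma\bar f)\geq\bar f$ if $\lambda<0$.

At all other points, the choice of $C_0$ gives $w\leq\bar f$ if $\lambda>0$. Similarly, the choice of $c_0$ gives $\bar f\leq w$ if $\lambda<0$, because $\bar f=0$ on $\{\delta<1\}$. Lemma \ref{comp} now yields $|w-w_0|\leq|\lambda|w_0^{1+\eta}$, which is the claim with $\beta=2\eta$. \cq

The first step only uses $s>4$. Applied to half-spaces, it gives
\begin{equation}\label{radius}
\P_0\Big(\max_{v\in\T}|U_v|\geq t\Big)\leq Ct^{-2}.
\end{equation}
We also record the consequences of the proposition for the function
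$$a(x)=g'(1-\Gamma w(x))=\psi'(\Gamma w(x)).$$
We have $\Gamma\varrho\geq c\varrho$, since $1+\delta(x+y)\leq(1+\delta(x))\br y$. In $K$, the equation $w=\psi(\Gamma w)$ and the bound $\psi(t)\geq t\psi(1)$ give $\Gamma w=w+O(w^2)$. Therefore
\begin{equation}\label{aest}
1-a\geq c\varrho\ \hbox{ on }\X,\qquad a=1-u+O(\delta^{-2-\beta})\ \hbox{ on }\X\cap\{\delta\geq1\}.
\end{equation}

\section{A killed random walk}

Let $(S_k)$ be the Markov chain on $\X$ with sub-Markovian kernel
$$Af=a\,\Gamma(\one_Kf).$$
From $x$, the chain is killed with probability $1-a(x)$. Otherwise it jumps according to $\gamma$, and it is killed if it lands outside $K$. We write $P_x$ and $E_x$ for its law and expectation, and all functions vanish at the cemetery point. Let $G=\sum_{k\geq0}A^k$ and $\tau_r=\inf\{k:|S_k|\geq r\}$, with $\tau_r=\infty$ if the chain is killed first. The chain is killed at most once, so $G(1-a)\leq1$, and (\ref{aest}) gives
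\begin{equation}\label{Grho}
G\varrho\leq C.
\end{equation}

We begin with two facts about the eigenfunctions.

\begin{lemma}\label{eigen}
There is $b_0\in(0,p)$ such that $|H_j(x)|\leq C_j\delta(x)^{b_0}|x|^{p_j-b_0}$ for every $j$. The span of the $\varphi_j$ is uniformly dense in the space of continuous functions on $S^{d-1}$ which vanish outside $\Sigma$.
\end{lemma}

\proof The semigroup $e^{-t{\cal L}}$ is dominated by the heat semigroup of the sphere. It is therefore a contraction of $L^\infty$ and is bounded from $L^2$ to $L^\infty$. In particular, each $\varphi_j$ is bounded.

Since $\varphi_j\in H^1_0(\Sigma)$, Kato's inequality gives $\Delta|H_j|\geq2u|H_j|\one_K$ weakly in $\R^d\setminus\{0\}$. Let $z\in K^c$ with $|z|\geq1/2$, and let $t\leq1/4$. By (\ref{ubound}), $\Delta|H_j|\geq ct^{-2}|H_j|$ in $B(z,t)$. The mean value inequality for this operator gives
$$\sup_{B(z,t/2)}|H_j|\leq\vartheta\sup_{B(z,t)}|H_j|,$$
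with $\vartheta<1$ independent of $z,t,j$. Iteration and homogeneity prove the first assertion. In particular, $H_j$ is continuous on $\R^d$.

If $f\in C_c^\infty(\Sigma)$, the eigenfunction expansion of $e^{-t{\cal L}}f$ converges uniformly, and $\|e^{-t{\cal L}}f-f\|_\infty\leq t\|{\cal L}f\|_\infty$. This proves the second assertion. \cq

From now on, we fix $b>0$ such that $b\leq\min(b_0,\beta)$ and $p+b\leq\min(s,p_2)$.

\begin{lemma}\label{approx}
Let $q\in[b,s]$, and let $f$ be measurable with $|f(y)|\leq\delta(y)^b\br y^{q-b}$ on $\R^d$. Let $x\in\X$. If $x\in K$, assume that $\Delta f=2uf$ in $B(x,\delta(x))$. Then
$$|Af(x)-f(x)|\leq C\varrho(x)\br x^{q-b}.$$
\end{lemma}

\proof If $\delta=\delta(x)\leq1$, both $|f(x)|$ and $\Gamma|f|(x)$ are at most $C\br x^{q-b}$. Suppose that $\delta>1$ and put $m=\delta^b\br x^{q-b}$. Interior estimates give $|\nabla^kf|\leq Cm\delta^{-k}$ on $B(x,\delta/2)$ for $k\leq3$. For $|y|\geq\delta/2$ we have $|f(x+y)|\leq Cm(|y|/\delta)^s$. Hence, by (\ref{taylor}),
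$$\Gamma f(x)=(1+u(x))f(x)+O(m\delta^{-3}).$$
Multiplying by $a(x)$ and using (\ref{aest}), we get $Af(x)-f(x)=O(m\delta^{-2-\beta})$. This suffices since $b\leq\beta$. \cq

\begin{proposition}\label{reach}
For every $x\in\X$ and $r>0$, we have $P_x(\tau_r<\infty)\leq C(\br x/r)^p$.
\end{proposition}

\proof Let $D_0=B_2$ and $m_0=1$. For $i\geq1$, let $D_i=B_{2^{i+1}}\setminus B_{2^i}$ and $m_i=P_x(\tau_{2^i}<\infty)$. The strong Markov property and (\ref{Grho}) give
\begin{equation}\label{shell}
G(\varrho\one_{D_i})(x)\leq Cm_i,\qquad G\one_{D_i}(x)\leq C4^im_i.
\end{equation}
Let $r=2^k\geq\br x$ and $\eta\in(0,1)$. On $\{\tau_{2r}<\infty\}$, one of the following events occurs:
\begin{description}
\item{(a)} the chain visits $\{\delta\geq\eta r\}$ strictly before $\tau_{2r}$;
\item{(b)} $|S_{\tau_r}|\geq3r/2$;
\item{(c)} after $\tau_r$, the chain moves a distance at least $r/2$, making all its jumps from points of $\{\delta<\eta r\}$.
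\end{description}

On $B_{2r}\cap\{\delta\geq\eta r\}$ we have $H\geq c_\eta r^p$. Optional stopping for $H(S_i)$, Lemma \ref{approx} with $q=p$, and (\ref{shell}) bound the probability of (a) by
\begin{equation}\label{abound}
C_\eta\,r^{-p}\Big(\br x^p+\sum_{i\leq k}2^{i(p-b)}m_i\Big).
\end{equation}

Event (b) requires a jump of size at least $r/2$ from $B_r$. Its probability is at most $Cr^{-s}\sum_{i\leq k}4^im_i$. This is also bounded by (\ref{abound}), because $r^{p-s}4^i\leq2^{i(p-s+2)}\leq2^{i(p-b)}$.

In case (c), the chain is killed at each step with probability at least $c(1+\eta r)^{-2}$. Kolmogorov's maximal inequality, applied to the free walk up to an independent geometric time, bounds the probability of (c) by $C(1+\eta r)^2r^{-2}m_k$. We fix $\eta$ and $r_0$ so that this is at most $2^{-p-1}m_k$ for $r\geq r_0$.

Set $y_k=2^{kp}\br x^{-p}m_k$. We have obtained
$$y_{k+1}\leq\tfrac12y_k+C+C\sum_{i\leq k}2^{-ib}y_i.$$
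This also holds when $2^k<\max(r_0,\br x)$, because then $y_{k+1}\leq C$. Consequently, $y_k^*=\max_{i\leq k}y_i$ satisfies $y^*_{k+1}\leq C+C\sum_{i\leq k}2^{-ib}y_i^*$. The discrete Gronwall lemma shows that $y_k^*\leq C$, uniformly in $x$. \cq

Inserting the bound $m_i\leq C\min(1,2^{-ip}\br x^p)$ into (\ref{shell}) and summing, we get, for $r\geq1$,
\begin{align}
G(\varrho\br\cdot^{p-b})(x)&\leq C\br x^{p-b},\label{G1}\\
G(\varrho\br\cdot^p\one_{B_r})(x)&\leq C\br x^p\log(2r),\label{G2}\\
G(\br\cdot^p\one_{B_r})(x)&\leq C\br x^pr^2.\label{G3}
\end{align}
The overshoot is controlled in the same way. If $|x|<r$ and $\ve>0$,
\begin{equation}\label{over}
E_x\big[\br{S_{\tau_r}}^p;\,|S_{\tau_r}|>(1+\ve)r\big]\leq C_\ve r^{p-s}G\one_{B_r}(x)\leq C_\ve r^{-b}\br x^p.
\end{equation}
For the last step, use $r^{p-s+b}\leq2^{i(p-s+b)}$ for $2^i\leq r$, and $s>2+b$. Together with Proposition \ref{reach}, this gives
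\begin{equation}\label{pmom}
E_x[\br{S_{\tau_r}}^p]\leq C\br x^p.
\end{equation}

We now define
$$h=H+G(AH-H).$$
By Lemma \ref{approx} and (\ref{G1}), the series converges absolutely and $|h-H|\leq C\br\cdot^{p-b}$. Moreover, $h=\lim_kA^kH\geq0$ and $Ah=h$.

Remark (a) of Section 2 follows. Indeed, $h>0$ on $\{|y|\geq R,\ \delta(y)\geq\eta|y|\}$ for large $R$. Also, $a(y)>0$ whenever $\gamma(K-y)>0$, since $1-\Gamma w(y)\geq\mu(0)\gamma(K-y)$. It remains to use $h=A^kh$.

\begin{proposition}\label{exit}
Let $x_n\in\X$ and $r_n>0$ satisfy $\br{x_n}/r_n\to0$ and $h(x_n)\br{x_n}^{-p}\to\ell$. If $F$ is bounded and continuous on $\R^d$ and vanishes outside $K$, then
$$(r_n/\br{x_n})^p\,E_{x_n}[F(S_{\tau_{r_n}}/r_n)]\longrightarrow\ell\int_\Sigma F(\theta)\varphi(\theta)\,d\theta.$$
The convergence is uniform over bounded equicontinuous families of such functions.
\end{proposition}

\proof We drop the index $n$. The measures $(r/\br x)^pP_x(S_{\tau_r}/r\in\cdot)$ have bounded mass. By (\ref{over}), they are tight and every subsequential limit $m$ is carried by the unit sphere. It suffices to identify the restriction of $m$ to $\Sigma$.

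Since $h$ is bounded on $B_r$, optional stopping gives $h(x)=E_x[h(S_{\tau_r})]$. By (\ref{pmom}), replacing $h$ by $H$ on the right costs $O(r^{-b}\br x^p)$. Using (\ref{over}) again, we get $\int\varphi\,dm=\ell$.

Let $j\geq2$ and $f=r^{p+b-p_j}H_j\one_{B_{2r}}$. Since $p_j\geq p+b$, we have $|f|\leq C_j\delta^b\br\cdot^p$. Lemma \ref{approx} with $q=p+b$ thus applies at every point of $\X\cap B_r$. Optional stopping and (\ref{G2}) give
$$|E_x[f(S_{\tau_r})]|\leq C_j\br x^{p+b}+C_j\br x^p\log(2r).$$
Dividing by $r^b\br x^p$ and passing to the limit, we get $\int\varphi_j\,dm=0$. By Lemma \ref{eigen}, $m$ agrees with $\ell\varphi(\theta)d\theta$ on $\Sigma$. \cq

\section{An upper bound for trees with a fixed size}

For $v\in\T$, let $\T^{[v]}$ be the subtree rooted at $v$, and let $\T^{(v)}$ be the tree obtained by removing the strict descendants of $v$. Both keep their original positions. Let $\A_v$ be the event that all vertices of $\T^{(v)}$ other than the root lie in $K$.

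Given $v\in\T$ and the spatial tree $\T^{(v)}$, the spatial tree $\T^{[v]}$ has law $\P_{U_v}$. The event $\A$ holds if and only if $\A_v$ holds and $\T^{[v]}$ satisfies $\A$. If $v_0,\ldots,v_k=v$ is the ancestral line of a vertex $v$ at generation $|v|=k$, then
\begin{equation}\label{many}
\E_x\Big[\sum_{|v|=k}\one_{\A_v}f(U_{v_0},\ldots,U_{v_k})\Big]=E_x[f(S_0,\ldots,S_k)].
\end{equation}
Indeed, an ancestor at position $y$ contributes the factor $\sum_jj\mu(j)(1-\Gamma w(y))^{j-1}=a(y)$, which accounts for the choice of the next ancestor and for the other subtrees staying in $K$.

Let $|x|<r$. Denote by ${\cal I}_r$ the set of vertices whose entire ancestral line lies in $B_r$, and by ${\cal E}_r$ the set of their children which are not in ${\cal I}_r$. We define a measure $\nu=\nu_{x,r}$ on spatial trees with a marked leaf by
$$\nu(f)=\E_x\Big[\sum_{v\in{\cal E}_r}\one_{\A_v}f(\T^{(v)},v)\Big].$$
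Under $\nu$, we put $X=U_v$ and $N=|\T^{(v)}|-1$. By (\ref{many}), $\nu(X\in\cdot)=P_x(S_{\tau_r}\in\cdot)$. Finally, set $Q_n(x)=\P_x(|\T|=n,\,\A)$.

The following identity takes care of the conditioning on the size. Let $\chi(t)=(2t-1)^+$. For a fixed $n\geq2$, put
$$\chi_v=\chi(|\T^{[v]}|/n),\qquad D_v=\chi_v-\sum_{v'\ {\rm child\ of}\ v}\chi_{v'}.$$
On $\{|\T|=n\}$, at most one child of $v$ contributes to the last sum, so that $D_v\geq0$. Since $\chi_\varnothing=1$, telescoping gives
\begin{equation}\label{tele}
1=\sum_{v\in{\cal E}_r}\chi_v+\sum_{v\in{\cal I}_r}D_v.
\end{equation}
Integrating over $\{|\T|=n\}\cap\A$, we obtain
\begin{equation}\label{dec}
Q_n(x)=\nu\big(\chi(1-N/n)\,Q_{n-N}(X)\big)+R_n,
\end{equation}
where $R_n=\E_x[\sum_{v\in{\cal I}_r}D_v;\,|\T|=n,\,\A]\geq0$.

\begin{proposition}\label{upper}
For all $n$ and $x\in\X$, we have $Q_n(x)\leq C\br x^pn^{-3/2-p/4}$. If $r\geq1$ and $|x|<r$, then $R_n\leq Cr^2\br x^pn^{-2-p/4}$.
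\end{proposition}

\proof The quantity
$$L_n=\sup_{m\leq n,\ y\in\X}m^{3/2+p/4}\br y^{-p}Q_m(y)$$
is finite. For $n/2<m\leq n$, let $d_m(y)=\E_y[D_\varnothing;\,|\T|=m,\,\A]$.

Suppose that $|\T|=m$ and that the root has $j$ children. The largest of their subtrees has size $m_1\geq n/(4j)$, and $D_\varnothing\leq\min(1,2(m-m_1)/n)$. Here $m-m_1-1$ is the total size of the $j-1$ other subtrees. Note that $\E_0[\min(1,|\T|/n)]\leq Cn^{-1/2}$. We choose the largest subtree, condition on the others, and drop the spatial constraint on them. This gives
\begin{align*}
d_m(y)&\leq\sum_{j\geq1}j\mu(j)\,Cjn^{-1/2}\max_{n/(4j)\leq m_1\leq n}\Gamma Q_{m_1}(y)\\
&\leq CL_n\br y^pn^{-2-p/4}\sum_{j\geq1}\mu(j)j^{7/2+p/4}.
\end{align*}
The last series converges. Since $D_v=0$ unless $|\T^{[v]}|>n/2$, formulas (\ref{many}) and (\ref{G3}) yield
\begin{equation}\label{Rn}
R_n\leq G\Big(\one_{B_r}\max_{n/2<m\leq n}d_m\Big)(x)\leq CL_n\,r^2\br x^pn^{-2-p/4}.
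\end{equation}

Take $r=\ve n^{1/4}$ with $\ve\in(0,1)$, and suppose first that $r\geq1$ and $|x|<r$. By Proposition \ref{reach}, the first term in (\ref{dec}) is at most $Cn^{-3/2}(\br x/r)^p$. Hence
$$Q_n(x)\leq(C\ve^{-p}+C\ve^2L_n)\br x^pn^{-3/2-p/4}.$$
In the remaining cases $r\leq\br x$, and the same bound follows from $Q_n\leq\pi_n$. As $L_n$ is nondecreasing, we get $L_n\leq C\ve^{-p}+C\ve^2L_n$. For small $\ve$, this shows that $(L_n)$ is bounded. The second assertion then follows from (\ref{Rn}). \cq

\section{Removing the base of the tree}

We will use a complete metric on ${\cal C}$ for which small changes of scale are uniformly small. Let $\iota(z)=z\log(1+|z|)/|z|$, on $\R$ or on $\R^d$. This is a $1$-Lipschitz homeomorphism, and $|\iota(\lambda z)-\iota(z)|\leq|\log\lambda|$. Given $f\in{\cal C}$, apply $\iota$ to its two components, and extend the result to $[-1,2]$ by making it constant on $[-1,0]$ and on $[1,2]$. Call this function $\tilde f$, and set
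$${\rm dist}(f_1,f_2)=\inf_\phi\max\Big(\sup_{t<t'}\Big|\log\frac{\phi(t')-\phi(t)}{t'-t}\Big|,\ \|\tilde f_1\circ\phi-\tilde f_2\|_\infty\Big),$$
where $\phi$ ranges over the increasing homeomorphisms of $[-1,2]$. This is the complete Skorokhod metric of \cite[Section 12]{Bi}, restricted to a closed set of continuous functions. It is therefore complete and induces the uniform topology on ${\cal C}$.

We write $\|\cdot\|$ for the associated dual bounded Lipschitz norm. On finite positive measures, it is complete and metrizes weak convergence. Define the measures
$$M_n(x)=\P^n_x(\Theta\in\cdot\,,\ \A),\qquad M(z)=P((\eg,Z^z)\in\cdot\,,\ {\cal R}^z\subset K).$$
Clearly $M(z)=0$ for $z\notin K$. For $z\in K$, we have $M(z)\neq0$, because a centered Gaussian measure charges every ball around the origin.

\begin{lemma}\label{macro}
If $x_n\in\X$ and $\kappa n^{-1/4}x_n\to z$, then $\|M_n(x_n)-M(z)\|\to0$. Consequently, $M$ is continuous, $\|M(z)\|\leq C|z|^p$, and for every $R$,
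$$\sup_{x\in\X,\ |x|\leq Rn^{1/4}}\|M_n(x)-M(\kappa n^{-1/4}x)\|\longrightarrow0.$$
\end{lemma}

\proof Let ${\cal O}$ be the interior of $K^c$ under (A), and a countable dense subset of $K^c$ under (B). As in (\ref{ubound}), $\N_y({\cal R}\cap{\cal O}\neq\varnothing)\geq c\delta(y)^{-2}$ for $y\in K$.

Suppose first that $z\in K$. We claim that a.s., if ${\cal R}^z$ meets $K^c$, then it meets ${\cal O}$. Under $\N_z$, let $T$ be the first time when the tip of the snake belongs to $K^c$. On $\{T<\infty\}$, let $({\rm w}(t))_{0\leq t\leq\zeta}$ be the snake path at time $T$. By the strong Markov property and \cite[Lemma V.5]{Zu}, the subtrees which branch off ${\rm w}$ after time $T$ form a Poisson measure with intensity $2\,dt\,\N_{{\rm w}(t)}$.

All paths of the snake satisfy L\'evy's modulus of continuity, up to a common random constant (see \cite[Theorem III.1.3]{Pe} for the equivalent statement on the historical process). Hence, for $t$ near $\zeta$,
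$$\delta({\rm w}(t))^2\leq|{\rm w}(t)-{\rm w}(\zeta)|^2=O\Big((\zeta-t)\log\frac1{\zeta-t}\Big).$$
The integral of $\delta({\rm w}(t))^{-2}$ thus diverges at $\zeta$, and the snake visits ${\cal O}$ immediately after $T$. For every $t_0<1$, the law of the normalized snake up to time $t_0$ is absolutely continuous with respect to the corresponding law under $\N_z$. Since $Z^z(1)=z\in K$, the claim follows.

Realize the convergence of Theorem \ref{JM} almost surely. On $\{{\cal R}^z\subset K\}$, the event $\A$ holds for all large $n$. On the other hand,
$$\liminf\P^n_{x_n}(\A^c)\geq P({\cal R}^z\cap{\cal O}\neq\varnothing)=P({\cal R}^z\not\subset K).$$
Under (A), the inequality holds because ${\cal O}$ is open. Under (B), apply Theorem \ref{LGL}(ii) to finite subsets of ${\cal O}$, choosing $o^n_i\in\X\setminus K$. It follows that $\one_\A$ converges in probability to $\one_{\{{\cal R}^z\subset K\}}$, which gives the first assertion.

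If $z\notin K$, we must show that $\P^n_{x_n}(\A)\to0$. Under (A), the ancestral line of the vertex coded by time $1/2$ carries a Brownian path started from $z$. By Blumenthal's law it enters ${\cal O}$ a.s., and we conclude from Theorem \ref{JM}. Under (B), choose $o_n\in\X\setminus K$ with $|x_n-o_n|=o(n^{1/4})$. Then apply Proposition \ref{upper} to the cone $\R^d\setminus\{0\}$ and the starting point $x_n-o_n$. This cone has $\omega=2(4-d)$ and exponent smaller than $4$, so it satisfies our assumptions.

Continuity and local uniformity follow from the convergence along all sequences. The bound on $\|M(z)\|$ follows from Proposition \ref{upper}. \cq

\begin{lemma}\label{base}
For every $\eta\in(0,1/8)$, there are $\ve(\eta)\in(0,1/2)$ and $r(\eta)\geq1$ with the following property. If $r(\eta)\leq r\leq\ve(\eta)n^{1/4}$, $|x|<r$ and $\eta n\leq N_0\leq n/2$, then
\begin{equation}\label{small}
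\nu\big(\br X^p;\ N>\eta n\hbox{ or }|X|>2r\big)\leq\eta\br x^p
\end{equation}
and
\begin{equation}\label{remove}
\big\|M_n(x)-\nu\big(M_{n-N}(X);\ N\leq N_0,\ |X|\leq2r\big)\big\|\leq C\eta\,\br x^pn^{-p/4},
\end{equation}
where $C$ does not depend on $\eta$.
\end{lemma}

\proof We take $\ve(\eta)<\eta/4$. Let ${\cal G}$ be the event that $|X|\leq2r$, $N\leq\eta n$, the height of $\T^{(v)}$ is at most $\eta n^{1/2}$, and all its positions lie in $B_{\eta n^{1/4}}$.

To each strict ancestor $v'$ of $v$ we assign a cost. It is $2/(\eta n^{1/2})$, plus the following three terms for each child $v''$ of $v'$ off the ancestral line of $v$:
$$\min\Big(1,\frac{2|\T^{[v'']}|}{\eta n}\Big),\qquad\one_{\{{\rm height}(\T^{[v'']})\geq\eta n^{1/2}/2\}},\qquad\one_{\{\max_{\T^{[v'']}}|U-U_{v'}|\geq\eta n^{1/4}/2\}}.$$
If $|X|\leq2r$ and the total cost is less than $1$, then ${\cal G}$ holds.

For an unconditioned subtree, each of the three terms has mean at most $C_\eta n^{-1/2}$. This follows from the asymptotics of $\pi_n$, Kolmogorov's estimate for the survival probability, and (\ref{radius}), respectively. We now sum over $v'$ using (\ref{many}), and drop the constraint on the side subtrees of $v'$. If $v'$ is at $y$, the rest of the ancestral line has weight at most
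$$\int P_{y+y'}(\tau_r<\infty)\,\gamma(dy')\leq C(\br y/r)^p.$$
Since $\mu$ has finite variance, the $\nu$-integral of the total cost is at most
$$C_\eta n^{-1/2}r^{-p}\,G(\br\cdot^p\one_{B_r})(x)\leq C_\eta r^2n^{-1/2}(\br x/r)^p.$$
Together with (\ref{over}), this gives
\begin{equation}\label{bad}
\nu(\br X^p;\,{\cal G}^c)\leq(Cr^{-b}+C_\eta r^2n^{-1/2})\br x^p\leq\eta\br x^p
\end{equation}
for a suitable choice of $\ve(\eta)$ and $r(\eta)$. This proves (\ref{small}).

Suppose that $|\T|=n$ and that $(\T^{(v)},v)$ satisfies ${\cal G}$. We claim that
\begin{equation}\label{close}
{\rm dist}(\Theta(\T),\Theta(\T^{[v]}))\leq C\eta.
\end{equation}
The subtree is explored during an interval $[t_1,t_2]\subset[0,1]$ of length at least $1-2\eta$. Let $\phi$ be the piecewise linear map sending $-1,0,1,2$ to $-1,t_1,t_2,2$. Its slopes are $1+O(\eta)$. On $[0,1]$, the function $\Theta(\T)\circ\phi$ is obtained from $\Theta(\T^{[v]})$ by multiplying the components by $(1-N/n)^{1/2}$ and $(1-N/n)^{1/4}$, and adding $O(\eta)$ to the first one. Outside $[0,1]$, both extended functions are $O(\eta)$. The properties of $\iota$ give (\ref{close}).

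Let $F$ be $1$-Lipschitz with $|F|\leq1$. Multiply (\ref{tele}) by $F(\Theta)/\pi_n$ and integrate over $\{|\T|=n\}\cap\A$. By Proposition \ref{upper} and (\ref{bad}), the sum over ${\cal I}_r$ contributes $O(\eta\br x^pn^{-p/4})$, and so do the vertices of ${\cal E}_r$ for which ${\cal G}$ fails.

In the remaining terms, we replace $F(\Theta(\T))$ by $F(\Theta(\T^{[v]}))$, and we replace $\chi_v$ and $\pi_{n-N}/\pi_n$ by $1$. If $r(\eta)$, and hence $n$, is large, each replacement makes an error $O(\eta)$. By Proposition \ref{upper} and (\ref{pmom}), this error is integrated against a measure of mass at most $Cn^{-p/4}\nu(\br X^p)\leq C\br x^pn^{-p/4}$. We obtain (\ref{remove}) with ${\cal G}$ in place of $\{N\leq N_0,\,|X|\leq2r\}$. The latter event contains ${\cal G}$, and the difference is again controlled by Proposition \ref{upper} and (\ref{bad}). \cq

The next lemma shows that the loss of size in (\ref{remove}) is harmless, even for starting points very close to the apex.

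\begin{lemma}\label{size}
For every $\eta\in(0,1/8)$, there is $\eta'\in(0,1/2)$ such that, for all large $n$, all $m\in[(1-\eta')n,n]$ and all $y\in\X$ with $|y|\leq n^{1/4}$,
$$\|M_m(y)-M_n(y)\|\leq C\eta\,\br y^pn^{-p/4}.$$
\end{lemma}

\proof Let $\ve=\ve(\eta)$ and $r=\ve(n/2)^{1/4}$. By Lemma \ref{macro} and the uniform continuity of $M$ on compact sets, we can choose $\eta'$ such that, for large $n$,
\begin{equation}\label{uc}
\|M_{m-k}(y')-M_{n-k}(y')\|\leq\eta\ve^p
\end{equation}
whenever $0\leq k\leq n/8$ and $|y'|\leq n^{1/4}$. If $|y|\geq r$, the case $k=0$ gives the result. If $|y|<r$, apply (\ref{remove}) to both sizes $m$ and $n$, with this value of $r$ and with $N_0=n/8$. The same measure $\nu_{y,r}$ appears in both formulas. Its mass is at most $C\ve^{-p}\br y^pn^{-p/4}$, and the two integrands differ by at most (\ref{uc}). \cq

\section{Proof of the main result}

We now prove Theorems \ref{main} and \ref{cont}. Since $h\leq C\br\cdot^p$, it is enough to consider subsequences along which $h(x_n)\br{x_n}^{-p}$ has a limit $\ell$. For $t>0$, set
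$$\Lambda_t=t^{-p}\int_\Sigma M(t\theta)\,\varphi(\theta)\,d\theta.$$
This finite measure on ${\cal C}$ does not depend on $\mu$ or $\gamma$.

\medskip
\noindent{\it First step.} Fix $\eta\in(0,1/8)$, let $\eta'$ be as in Lemma \ref{size}, and put $\eta''=\min(\eta,\eta')$. Let $0<\ve\leq\ve(\eta'')$, $r=\ve n^{1/4}$ and $\nu=\nu_{x_n,r}$. Write $J=\{N\leq\eta''n,\ |X|\leq2r\}$. The symbol $\approx$ means that the difference has norm at most $C\eta\br{x_n}^pn^{-p/4}$ for large $n$, with $C$ independent of $\eta$ and $\ve$. Then
\begin{align*}
M_n(x_n)&\approx\nu(M_{n-N}(X);\,J)&&\hbox{by (\ref{remove}),}\\
&\approx\nu(M_n(X);\,J)&&\hbox{by Lemma \ref{size} and (\ref{pmom}),}\\
&\approx\nu(M(\kappa n^{-1/4}X);\,J)&&\hbox{by Lemma \ref{macro} and Proposition \ref{reach},}\\
&\approx\nu(M(\kappa\ve X/r))&&\hbox{by (\ref{small}) and }\|M(z)\|\leq C|z|^p.
\end{align*}
Apply Proposition \ref{exit} to the functions $y\mapsto\int F\,dM(\kappa\ve y)$, where $F$ is $1$-Lipschitz and $|F|\leq1$. These functions vanish outside $K$ and form a bounded equicontinuous family. We get
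\begin{equation}\label{final}
\limsup_{n\to\infty}\big\|n^{p/4}\br{x_n}^{-p}M_n(x_n)-\kappa^p\ell\,\Lambda_{\kappa\ve}\big\|\leq C\eta.
\end{equation}

There are sequences with $\ell>0$: let $x_n$ tend to infinity slowly, within bounded distance of a ray of $K$. For such a sequence, (\ref{final}) shows that $(\Lambda_t)$ is Cauchy as $t\downarrow0$. By completeness, it converges to a finite measure $\Lambda$, which depends only on $K$. Returning to a general sequence in (\ref{final}), we obtain
\begin{equation}\label{limit}
n^{p/4}\br{x_n}^{-p}M_n(x_n)\longrightarrow\kappa^p\ell\,\Lambda.
\end{equation}

\noindent{\it Second step.} We show that $\Lambda\neq0$. Take a sequence with $\ell>0$, and a compact set $K_0\subset K$ whose interior meets $\Sigma$. By Proposition \ref{exit}, there is $c_1>0$ such that, for each fixed $\ve$ and all large $n$,
$$\nu(X/r\in K_0)\geq2c_1(\br{x_n}/r)^p,\qquad\hbox{where }r=\ve n^{1/4}.$$
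Choose $\eta<\min(c_1,1/8)$ and $\ve=\ve(\eta)$. Since $|X|\geq r$, the bound (\ref{small}) gives
$$\nu(X/r\in K_0,\ N\leq n/4)\geq c_1(\br{x_n}/r)^p.$$
The mass of $M$ is continuous and positive on $K$. By Lemma \ref{macro}, we thus have $Q_{n-N}(X)\geq c_\ve n^{-3/2}$ on the preceding event, for large $n$. As $R_n\geq0$, formula (\ref{dec}) yields $\P^n_{x_n}(\A)\geq c'_\ve\br{x_n}^pn^{-p/4}$. Hence $\Lambda\neq0$.

Set $c_K=\Lambda({\cal C})$ and ${\bf Q}_K=\Lambda/c_K$. Theorem \ref{main} follows from (\ref{limit}).

\medskip
\noindent{\it Third step.} Let $z_k\to0$ with $z_k\neq0$. By Lemma \ref{macro}, we can choose an increasing sequence $(n_k)$ and points $x_k\in\X$ such that $|x_k|\to\infty$ and
$$|\kappa n_k^{-1/4}x_k-z_k|\leq|z_k|^2,\qquad\|M_{n_k}(x_k)-M(z_k)\|\leq|z_k|^{p+1}.$$
We have $h(x_k)=H(x_k)+o(|x_k|^p)$, and $H$ is continuous and homogeneous. Thus (\ref{limit}) gives
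$$\|M(z_k)-H(z_k)\Lambda\|=o(|z_k|^p).$$
This proves Theorem \ref{cont}. \cq

\section{Applications to planar cones}

Let $p(\alpha)$ be the exponent of the wedge $\{re^{i\theta}:r>0,\ 0<\theta<\alpha\}$. This wedge satisfies (A) if $\alpha<2\pi$. The slit plane, $\alpha=2\pi$, satisfies (B) for the normalized simple random walk.

Recall the Eisenstein series
$$E_4(q)=1+240\sum_{k\geq1}\frac{k^3q^k}{1-q^k}.$$
It is positive on $(-e^{-\pi\sqrt3},1)$, and tends to $0$ and to $\infty$ at the two ends of this interval.

\begin{proposition}\label{wedge}
Choose $q$ in this interval with $E_4(q)=(\alpha/\pi)^4$, and set
$$V_q(x)=96\sum_{k\geq1}\frac{kq^k}{1-q^k}(1-\cos2kx).$$
Then $p(\alpha)^2=4+(\pi/\alpha)^2\,{\cal E}$, where ${\cal E}$ is the lowest eigenvalue on $(0,\pi)$ of the Lam\'e operator
$$-\frac{d^2}{dx^2}+\frac{12}{\sin^2x}-4+V_q(x).$$
In particular, $p(\pi)=4$, $p(2\pi)=3$, and
$$7.015<p(\pi/2)<7.016,\qquad3.239<p(3\pi/2)<3.241.$$
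\end{proposition}

\proof The equation $\Delta u=u^2$ reads $\omega''+4\omega=\omega^2$. Hence $y=(\omega-2)/6$ solves $y''=6y^2-2/3$ and blows up at $0$ and $\alpha$. At its minimum $y_0$, we have $\omega>0$ and $\omega''\geq0$, so that $y_0\geq1/3$. Equality is excluded because $1/3$ is an equilibrium. Integrating the equation gives
$$\alpha=\int_0^\infty\big(t(t^2+3y_0t+3y_0^2-\tfrac13)\big)^{-1/2}dt.$$
This is strictly decreasing in $y_0>1/3$, so that $\alpha$ determines $y$.

The Weierstrass function with real period $\alpha$ and nome $q$ is
$$\wp(\theta)=\Big(\frac\pi\alpha\Big)^2\Big(\frac1{\sin^2x}-\frac13+\frac{V_q(x)}{12}\Big),\qquad x=\frac{\pi\theta}\alpha.$$
Its invariant is $g_2=\frac43(\pi/\alpha)^4E_4(q)=\frac43$, so it solves the same equation as $y$. Its minimum has absolute value at least $1/3$. Along the curve $\alpha=\pi E_4(q)^{1/4}$, this minimum varies continuously and equals $2/3$ at $q=0$. It is therefore at least $1/3$, and $y=\wp$. The equation $-\varphi''+2\omega\varphi=p^2\varphi$ now gives the formula for $p(\alpha)$.

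For $q=0$, the eigenvalues are $(4+j)^2-4$, $j\geq0$, and the ground state is $\sin^4x$. This gives $p(\pi)=4$.

For the slit plane, translation along the slit shows that $\partial_1u\geq0$. This nonzero function solves the linearized equation and equals $r^{-3}f(\theta)$, where $f=-2\omega\cos\theta-\omega'\sin\theta$. Thus $-f''+2\omega f=9f$. Since $\omega=6\theta^{-2}+2+O(\theta^2)$, the function $f$ is bounded near $0$, and by symmetry near $2\pi$. The indicial exponents are $4$ and $-3$, so $f$ vanishes to order $4$ at both ends. It is therefore the ground state, and $p(2\pi)=3$.

Finally, let $m$ and $v$ be the mean and the variance of $V_q$ under the density proportional to $\sin^8x$. The variational principle and Temple's inequality \cite[Theorem XIII.5]{RS} give
$$12+m-\frac v{9+\min V_q-m}\leq{\cal E}\leq12+m,$$
provided the denominator is positive. Under this density, $\cos2kx$ has mean $-\frac45,\frac25,-\frac4{35},\frac1{70}$ for $k=1,2,3,4$, and mean $0$ for $k\geq5$. Summing the rapidly convergent series, we find:
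\begin{center}
\begin{tabular}{c|cccc}
$\alpha$&$q$&$m$&$v$&$\min V_q$\\\hline
$\pi/2$&$\simeq-0.004052$&$\in(-0.6956,-0.6954)$&$<0.01$&$>-0.8$\\
$3\pi/2$&$\simeq0.014848$&$\in(2.630,2.632)$&$<0.12$&$0$
\end{tabular}
\end{center}
The stated bounds follow. \cq

We conclude with some consequences of Theorem \ref{main}. Below, $c$ and $c'$ are positive constants which depend on the model.

\begin{corollary}
{\rm (i)} The number of plane trees with $n$ vertices, labelled by points of $\{0,1,2,\ldots\}^2$ so that the root is at the origin and neighboring vertices are at distance $1$, is asymptotic to
$$c\,16^n\,n^{-3/2-p(\pi/2)/4}.$$

{\rm (ii)} Consider real centered displacements with a finite nonzero eighth moment. Under $\P^n_0$, let $Y_n$ be the conditional probability, given $\T$, that all vertices other than the root have positive positions. Then
$$\E^n_0[Y_n]\sim c\,n^{-1},\qquad\E^n_0[Y_n^2]\sim c'\,n^{-p(\pi/2)/4},\qquad p(\pi/2)/4\simeq1.754.$$

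{\rm (iii)} Embed a uniform labelled tree with $n$ vertices in $\R^2$ using standard Gaussian increments. Call a vertex maximal if no other vertex has both coordinates at least as large. The expected number of maximal vertices is asymptotic to
$$c\,n^{1-p(3\pi/2)/4},\qquad1-p(3\pi/2)/4\simeq0.190.$$

{\rm (iv)} Consider simple random walk on $\Z^d$ indexed by a tree with $n$ vertices, started from the origin. The probability that the vertices other than the root avoid the origin is asymptotic to $c\,n^{-1/\sqrt2}$ if $d=2$, and to $c\,n^{-(\sqrt{17}-1)/8}$ if $d=3$. If $d=2$, the probability that they avoid $\{0,1,2,\ldots\}\times\{0\}$ is asymptotic to $c\,n^{-3/4}$.
\end{corollary}

\proof In each case, $h$ is positive at the starting point by Remark (a) of Section 2.

For (i), take $\mu(k)=2^{-k-1}$, so that the tree is uniform, and start the walk from $(1,1)$ in the open quadrant. Then multiply by the total number $\frac{4^{n-1}}n\binom{2n-2}{n-1}$ of embedded trees.

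For (ii), take two independent systems of displacements on the same tree. Then $\E^n_0[Y_n]$ is the probability of staying in a half-plane, and $\E^n_0[Y_n^2]$ is the probability of staying in a quadrant.

For (iii), take $\mu$ Poisson. The tree is then a uniform labelled tree with an independent uniform root. By symmetry of the increments, the expectation equals $n\P^n_0(\A)$ for $K=\R^2\setminus[0,\infty)^2$.

For (iv), the cone $\R^d\setminus\{0\}$ has $\omega=2(4-d)$, so that $p(p+d-2)=4(4-d)$. The last assertion follows from $p(2\pi)=3$. \cq

\end{document}
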